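\documentclass[letterpaper,leqno,11pt,oneside]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[height=9.6in,width=5.95in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\aip}{\mathcal{A}_2}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\FU}{F_{\rm GUE}}
\newcommand{\FO}{F_{\rm GOE}}
\newcommand{\tq}{\tilde q}
\newcommand{\tp}{{\mathsf T}}
\newcommand{\eqd}{\overset{\rm (d)}{=}}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}
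\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}

\begin{document}

\title[An isoperimetric inequality for the Airy$_2$ process]{An isoperimetric inequality
for the Airy$_2$ process and the extremality of the Tracy--Widom law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Subtract an arbitrary function $g$ from the Airy$_2$ process and form
\[\sup_{t\in\rr}\{\aip(t)-g(t)\}.\]
These variables include the one-point marginals of the KPZ fixed point for all
deterministic initial data. We prove that each of them, unless it is almost surely
infinite, is distributed as a nondecreasing $1$-Lipschitz function of a GUE Tracy--Widom
variable. This is an exact counterpart of the Borell--Sudakov--Tsirelson inequality, with
the Tracy--Widom law in the role of the Gaussian. It gives optimal concentration bounds
which are uniform in the initial data. In particular, the variance of the height at time
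$\tau$ never exceeds $0.8131\ldots\tau^{2/3}$, and only a narrow wedge attains this value.
The result comes from a sharp differential inequality, whose extremal is given by the
Hastings--McLeod solution of Painlev\'e II.
\end{abstract}

\maketitle

\section{Introduction}

A randomly growing interface in the one dimensional KPZ class remembers how it was started.
At a large time $\tau$ its height fluctuates on the scale $\tau^{1/3}$, according to the
Tracy--Widom law $\FU$ \cite{TW94} if it grew from a point, and according to the
Tracy--Widom law $\FO$ if it grew from a line. Other initial shapes produce other laws, and
some of these have been measured in liquid crystal experiments \cite{FT20}.

All of them are encoded in one stationary process with continuous paths and marginal $\FU$,
the Airy$_2$ process $\aip$ of Pr\"ahofer and Spohn \cite{PS02}. The first evidence for this
was Johansson's identity \cite{Joh03}
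\begin{equation}\label{eq:GOE}
\pp\Big(\sup_{t\in\rr}\{\aip(t)-t^2\}\leq m\Big)=\FO(4^{1/3}m).
\end{equation}
Quastel and Remenik \cite{QR13} showed that restricting the supremum to a half line produces
the crossover laws $G^{2\to1}_\alpha$ of half-flat growth, and they explained why the
marginals of the other Airy processes should also solve variational problems for $\aip$.
This picture has since been established \cite{CLW16,MQR21,DOV22}. For
$g\colon\rr\to\rr\cup\{\infty\}$, not identically $\infty$, write
\[X_g=\sup_{t\in\rr}\{\aip(t)-g(t)\},\qquad F_g(m)=\pp(X_g\leq m).\]
Then the KPZ fixed point $\fh$ with deterministic initial data $\fh_0$ satisfies, for each
$\tau>0$ and $x\in\rr$,
\begin{equation}\label{eq:var}
\fh(\tau,x)\eqd\tau^{1/3}X_g,\qquad g(t)=t^2-\tau^{-1/3}\fh_0(x+\tau^{2/3}t).
\end{equation}

The one-point laws of the KPZ class therefore form an infinite dimensional family, and one
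would like to know what its members have in common. Fredholm determinant formulas are
available in great generality \cite{CQR13,MQR21,Rah26}, and they lead to solutions of the KP
equation \cite{QR22}, but their dependence on $g$ is very indirect. Tail estimates for
general initial data appear in \cite{MQR21}. Ferrari and Vet\H{o} \cite{FV21} determined the
far right tail up to polynomial factors when $g$ grows at least quadratically. It is also
known that $\aip$ has log-concave finite dimensional distributions \cite{BKM24}, and Quastel
and Rodriguez \cite{QRo26} recently proved that $(\log F_g)'''\geq0$ for initial data which
are bounded above. These results do not say how large the fluctuations can be. We answer
this question by showing that the droplet is the extreme case: the distance between any two
quantiles of $X_g$ is at most the distance between the same quantiles of $\FU$.

\subsection{Heuristics}

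The model for our result is a theorem about Gaussian processes. Let $Y$ be a continuous,
centered Gaussian process with unit variance. The isoperimetric inequality of Borell
\cite{Bor75} and Sudakov and Tsirelson \cite{ST74} implies that $\sup_t\{Y(t)-g(t)\}$, when
finite, is distributed as a nondecreasing $1$-Lipschitz function of $Y(0)$. Taking a
supremum can move the law a long way, but it cannot spread it out.

Two informal computations suggest that $\aip$ behaves in the same way. For small $\ep$ the
pair $(\aip(0),\aip(\ep))$ looks like $(M-Z,M+Z)$, with $Z$ a small Gaussian which is nearly
independent of $M$. The maximum of the pair is then $M+|Z|$, and $|Z|$ has smaller variance
than $Z$. At the other extreme, the values of $\aip$ at $n$ distant times are nearly
independent, and the variance of their maximum should be of order $(\log n)^{-2/3}$.

General principles do not give the inequality, however. Independent exponential variables
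form a stationary, positively associated, log-concave sequence, and yet the variance of the
maximum of $n$ of them increases with $n$. One can apply the Gaussian inequality to the top
eigenvalue of an $N\times N$ Hermitian Brownian motion, but in the units of $\aip$ this
bounds the fluctuations only by $N^{1/6}$. Comparison with Brownian motion through optimal
transport \cite{Wu24} gives sharp estimates for the increments of $\aip$, whereas we need to
control its height.

We borrow instead a strategy from geometry, where isoperimetric inequalities can be proved
through a differential inequality for the isoperimetric profile (see Bavard and Pansu
\cite{BP86}, and Ni and Wang \cite{NW16} for a formulation as a maximum principle). There
one considers an optimal region. The first variation says that its boundary has constant
mean curvature, and the second variation, together with a lower curvature bound, allows a
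comparison with the model space. Here we consider the worst barrier $g$ supported on a given
finite set of times. The differential equations of Tracy and Widom \cite{TW03} yield an
identity for $\log F_g$ which differs from the one for $\log\FU$ by terms of two kinds. Those
of the first kind have a favorable sign, and play the part of curvature. The remaining term
is a variance over the points of the barrier and has the wrong sign, but the first variation
forces it to vanish.

\subsection{Statement of main results}

We first recall the definition of $\aip$. For $t_1<\dots<t_n$, the extended Airy kernel is
\begin{equation}\label{eq:L}
L_{ij}(x,y)=\begin{cases}
\int_0^\infty d\lambda\,e^{-\lambda(t_i-t_j)}\Ai(x+\lambda)\Ai(y+\lambda)&\text{if }i\geq j,\\[2pt]
-\int_{-\infty}^0d\lambda\,e^{-\lambda(t_i-t_j)}\Ai(x+\lambda)\Ai(y+\lambda)&\text{if }i<j,
\end{cases}
\end{equation}
and for $\xi\in\rr^n$ one has
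\begin{equation}\label{eq:F}
F(\xi):=\pp\big(\aip(t_1)\leq\xi_1,\dots,\aip(t_n)\leq\xi_n\big)
=\det(I-L)_{L^2(\xi_1,\infty)\oplus\dots\oplus L^2(\xi_n,\infty)}.
\end{equation}
The process $\aip$ is the top curve of the Airy line ensemble \cite{PS02,CH14}, which is
determinantal with kernel $L$. Throughout, $\chi$ denotes a random variable with law $\FU$.
No regularity or growth condition is imposed on $g$.

\begin{thm}\label{thm:iso}
Let $g\colon\rr\to\rr\cup\{\infty\}$ be not identically $\infty$. Either $X_g=\infty$ almost
surely, or there is a nondecreasing $1$-Lipschitz function $T_g\colon\rr\to\rr$ such that
\[\sup_{t\in\rr}\{\aip(t)-g(t)\}\ \eqd\ T_g(\chi).\]
In particular, for all $a,m\in\rr$ and $s\geq0$,
\begin{equation}\label{eq:iso}
F_g(m)\geq\FU(a)\quad\Longrightarrow\quad F_g(m+s)\geq\FU(a+s).
\end{equation}
\end{thm}

This will be deduced from a stronger inequality, which involves one more derivative. Let $w$
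be the Hastings--McLeod solution of Painlev\'e II, that is, $w''=sw+2w^3$ and
$w(s)\sim\Ai(s)$ as $s\to\infty$. It is positive, and $w(s)^2\sim|s|/2$ as $s\to-\infty$
\cite{HM80}. By \cite{TW94},
\[U(s):=(\log\FU)'(s)=\int_s^\infty dx\,w(x)^2,\]
so $U$ is a decreasing diffeomorphism from $\rr$ onto $(0,\infty)$. Define the
\emph{Tracy--Widom profile} $\Phi$ by
\begin{equation}\label{eq:Phi}
\Phi(U(s))=w(s)^2=-U'(s),\qquad\Phi(0)=0.
\end{equation}
It is continuous on $[0,\infty)$, smooth and positive on $(0,\infty)$, and
$\Phi(u)\sim\sqrt u$ as $u\to\infty$.

\begin{thm}\label{thm:diff}
For every $g$ as above, $\log F_g$ is concave on the interior of $\{F_g>0\}$, and there it
satisfies
\begin{equation}\label{eq:diff}
-(\log F_g)''\geq\Phi\big((\log F_g)'\big)
\end{equation}
in the sense of distributions.
\end{thm}

Both theorems are sharp: if $g$ is finite at a single point, then $T_g$ is a translation and
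\eqref{eq:diff} is an equality. The next result shows that $T_g$ is a translation in no
other case. It also decides the alternative in Theorem \ref{thm:iso}, and shows that the
right tail decay $e^{-\frac43m^{3/2}(1+o(1))}$ found in \cite{QR13,FV21} holds whenever
$X_g$ is finite. Let $g_k=\inf_{[k,k+1]}g$.

\begin{prop}\label{prop:tail}
The variable $X_g$ is almost surely finite if and only if $g$ is bounded below and
\begin{equation}\label{eq:sum}
\sum_{k\in\zz}e^{-\frac43(m+g_k)^{3/2}}<\infty\quad\text{for some }m\geq-\inf g.
\end{equation}
In that case $T_g(s)-s$ is nonincreasing and tends to $-\inf g$ as $s\to\infty$. It is
constant if and only if $g$ is finite at exactly one point.
\end{prop}

We now translate these statements to random growth. A \emph{narrow wedge} is an initial
condition which equals $-\infty$ except at one point.

\begin{cor}\label{cor:kpz}
Let $\fh_0$ be any deterministic initial condition for which \eqref{eq:var} is finite, and
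put $X=\tau^{-1/3}\fh(\tau,x)$. Let $\mu_X$ and $\mu=-1.80\ldots$ be the medians of $X$ and
$\chi$.
\begin{enumerate}
\item[(i)] For all $s\geq0$,
\[\pp(X>\mu_X+s)\leq1-\FU(\mu+s),\qquad\pp(X<\mu_X-s)\leq\FU(\mu-s).\]
\item[(ii)] $\ee f(X-\ee X)\leq\ee f(\chi-\ee\chi)$ for every convex $f\colon\rr\to\rr$.
\item[(iii)] $\Var\fh(\tau,x)\leq\tau^{2/3}\Var\chi=0.8131\ldots\tau^{2/3}$, with equality
if and only if $\fh_0$ is a narrow wedge.
\item[(iv)] $X\eqd a\chi+b$ for some $a>0$ and $b\in\rr$ only if $\fh_0$ is a narrow wedge.
\end{enumerate}
\end{cor}

For flat data, Theorem \ref{thm:iso} and \eqref{eq:GOE} say that $\FO(4^{1/3}\,\cdot)$ is a
contraction of $\FU$. The variance in this case is $0.638\ldots$, in agreement with (iii).
The theorem applies equally to every crossover law $G^{2\to1}_\alpha$.

\begin{rem}
Let $\mathsf F(\tau,x,m)=\pp(\fh(\tau,x)\leq m)$. Up to normalization,
$\p_m^2\log\mathsf F$ solves the KP-II equation \cite{QR22}, and Theorem \ref{thm:diff}
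reads
\[-\p_m^2\log\mathsf F\geq\tau^{-2/3}\,\Phi\big(\tau^{1/3}\p_m\log\mathsf F\big).\]
Like the Li--Yau inequality for the heat equation, this bound does not involve the initial
data and is saturated by the solution started from a point. Note, however, that KP is
dispersive. The maximum principle in our proof acts on the space of barriers, and we do not
use the equation.
\end{rem}

\begin{rem}
For random initial data the results hold conditionally on $\fh_0$, so that
\[\Var\fh(\tau,x)\leq\tau^{2/3}\Var\chi+\Var\big(\ee[\fh(\tau,x)\,|\,\fh_0]\big).\]
The last term cannot be dropped, since the Baik--Rains law \cite{BR00} of stationary growth
has variance $1.150\ldots$\,.
\end{rem}

\subsection{Connection with last passage percolation}

Let $\omega(i,j)$, $i,j\geq1$, be independent with $\pp(\omega(i,j)=k)=(1-b)b^k$ for
$k\geq0$, where $0<b<1$. Let $G(i,j)$ be the largest total weight of an up-right path from
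$(1,1)$ to $(i,j)$. Johansson \cite{Joh03} proved that, for suitable constants
$c_1,c_2,c_3>0$,
\begin{equation}\label{eq:lpp}
\frac{G\big(N+\lfloor c_3N^{2/3}t\rfloor,N-\lfloor c_3N^{2/3}t\rfloor\big)-c_1N}{c_2N^{1/3}}
\ \xrightarrow[N\to\infty]{}\ \aip(t)-t^2
\end{equation}
in the sense of finite dimensional distributions. If the endpoint is instead free to move
along a deterministic curve which has a limit at this scale, the limiting law is some $F_g$
\cite{CLW16}. In this language Theorem \ref{thm:iso} says that freeing the endpoint never
increases the limiting fluctuations, whatever the curve. The model also enters our proof,
because the signs we need are visible before taking the limit in \eqref{eq:lpp}.

This point of view suggests two further questions, which we leave open. The first is whether
Theorem \ref{thm:iso} remains true when both endpoints are free, that is, for suprema of the
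Airy sheet of \cite{DOV22}. The second is whether, among concave initial data, the flat
profile is extremal in the opposite direction. The left tails computed in \cite{QRo26} for
parabolic data are consistent with this.

\section{Derivation of the inequality}

We will first prove \eqref{eq:diff} when $g$ is finite at only finitely many points
$t_1<\dots<t_n$, and then pass to the limit. The times stay fixed, and we regard the
probability $F$ in \eqref{eq:F} as a function of $\xi\in\rr^n$. Adding a scalar to a vector
means adding it to each coordinate, so that $F_g(m)=F(\xi+m)$ with $\xi_i=g(t_i)$. We write
$\p_i=\p/\p\xi_i$. For functions of $\xi$, a prime denotes the derivative
$\p_1+\dots+\p_n$ along the diagonal.

The probabilistic input is the following inequality, in which $\vee$ and $\wedge$ are taken
coordinatewise. Its proof, like those of Lemmas \ref{lem:reg} and \ref{lem:zero}, is given
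after the main argument.

\begin{lem}\label{lem:lattice}
For all $\xi,\eta\in\rr^n$ and $m\geq0$,
\begin{equation}\label{eq:lattice}
F(\xi)F(\eta)\leq F\big((\xi-m)\vee\eta\big)\,F\big(\xi\wedge(\eta+m)\big).
\end{equation}
Moreover, $F(\xi)\geq\prod_i\FU(\xi_i)>0$.
\end{lem}

Since the determinant in \eqref{eq:F} does not vanish, we may define $R$, $Q$ and
$\tilde Q$ by the equations
\begin{equation}\label{eq:inteq}
\begin{aligned}
R_{ij}(x,y)&=L_{ij}(x,y)+\sum_k\int_{\xi_k}^\infty dz\,L_{ik}(x,z)R_{kj}(z,y),\\
Q_i(x)&=\Ai(x)+\sum_k\int_{\xi_k}^\infty dz\,L_{ik}(x,z)Q_k(z),\\
\tilde Q_j(y)&=\Ai(y)+\sum_k\int_{\xi_k}^\infty dz\,\tilde Q_k(z)L_{kj}(z,y).
\end{aligned}
\end{equation}
Their boundary values form a matrix $r$ and two column vectors $q$ and $\tq$:
\[r_{ij}=R_{ij}(\xi_i,\xi_j),\qquad q_i=Q_i(\xi_i),\qquad\tq_i=\tilde Q_i(\xi_i).\]

\begin{lem}\label{lem:reg}
The functions $F$, $r$, $q$ and $\tq$ are real analytic on $\rr^n$. The values of $r$, $q$,
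$\tq$ and their derivatives at $\xi+m$ decay exponentially as $m\to\infty$. If some
coordinates of $\xi$ tend to $+\infty$ while the others converge, then $F$ and its
derivatives converge to those of the function \eqref{eq:F} for the remaining times (which is
$1$ if no time remains).
\end{lem}

Let $\Xi=\diag(\xi_i)$, $\Gamma=\diag(t_i)$ and $P=q\tq^\tp$. The main result of
\cite{TW03} states that $\p_i\log F=r_{ii}$ and
\begin{equation}\label{eq:TW}
q''=(\Xi-2r')q,\qquad(\tq'')^\tp=\tq^\tp(\Xi-2r'),\qquad r'=-P+[\Gamma,r].
\end{equation}
(These are equations (1)--(3) there. The unknowns called $q$ and $\tq$ in that paper are
matrices, and ours are their row sums and column sums, respectively. We have substituted the
third equation into the first two.) Differentiating \eqref{eq:inteq} in $\xi_j$ and solving
the resulting equations gives $\p_jR_{ik}(x,y)=-R_{ij}(x,\xi_j)R_{jk}(\xi_j,y)$,
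$\p_jQ_i(x)=-R_{ij}(x,\xi_j)q_j$ and $\p_j\tilde Q_i(y)=-\tq_jR_{ji}(\xi_j,y)$. Hence
\begin{equation}\label{eq:off}
\p_jr_{ii}=-r_{ij}r_{ji},\qquad\p_jq_i=-r_{ij}q_j,\qquad\p_j\tq_i=-\tq_jr_{ji}
\qquad\text{for }j\neq i.
\end{equation}

The two quantities to be compared are
\[u=(\log F)'\qquad\text{and}\qquad\phi=-u'.\]
By the diagonal part of the last equation in \eqref{eq:TW},
\begin{equation}\label{eq:phii}
\phi_i:=-\p_iu=-r_{ii}'=q_i\tq_i,\qquad\phi=\sum_i\phi_i=\tr P,\qquad\p_i\phi=\phi_i'.
\end{equation}
Lemma \ref{lem:lattice} provides two signs. With $m=0$ it says that $\log F$ is
supermodular, so $\p_i\p_j\log F\geq0$ for $i\neq j$. With $\xi=\eta+m+\ep e_i$, where $e_i$
is the $i$th basis vector and $\ep>0$, it reads
$F(\eta+m+\ep e_i)F(\eta)\leq F(\eta+\ep e_i)F(\eta+m)$, so $\p_i\log F$ is nonincreasing
along the diagonal. In view of \eqref{eq:off} and \eqref{eq:phii} this means that
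\begin{equation}\label{eq:signs}
r_{ij}r_{ji}\leq0\quad(i\neq j),\qquad\phi_i\geq0.
\end{equation}
In particular $u$ is nonincreasing in each coordinate. Sending all coordinates but one to
$+\infty$ and using Lemma \ref{lem:reg}, we get
\begin{equation}\label{eq:ulow}
u(\xi)\geq U(\min\nolimits_i\xi_i)>0.
\end{equation}

The following identity is the core of the argument. It rests on a multi-time version of the
relation $U=w'^2-sw^2-w^4$ of \cite{TW94}, from which the explicit dependence on $\xi$ can
be eliminated.

\begin{lem}\label{lem:id}
On all of $\rr^n$,
\begin{equation}\label{eq:id}
u=\phi^2-\tfrac12\phi''+2\sum_iq_i'\tq_i'+\sum_{i\neq j}(t_i-t_j)^2r_{ij}r_{ji}.
\end{equation}
\end{lem}

\begin{proof}
Using \eqref{eq:TW}, $\Xi'=I$ and $\tr(r'[\Gamma,r'])=0$, we find
\begin{gather*}
(\tq'\cdot q')'=\tr\big((\Xi-2r')P'\big),\qquad\big(\tr(\Xi P)\big)'=\phi+\tr(\Xi P'),\\
\big(\tr(r'^2)\big)'=2\tr\big(r'(-P'+[\Gamma,r'])\big)=-2\tr(r'P').
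\end{gather*}
So the derivative of $\tq'\cdot q'-\tr(\Xi P)-\tr(r'^2)$ is $-\phi=u'$. By Lemma
\ref{lem:reg}, both this expression and $u=\tr r$ tend to $0$ at $\xi+m$ as $m\to\infty$.
Therefore
\[u=\tq'\cdot q'-\tr(\Xi P)-\tr(r'^2).\]
Differentiating $\phi=\tq\cdot q$ twice gives
$\frac12\phi''=\tq'\cdot q'+\tr(\Xi P)-2\tr(r'P)$. Adding the two equations,
\[u+\tfrac12\phi''=2\,\tq'\cdot q'+\tr(P^2)-\tr\big((r'+P)^2\big).\]
Finally, $\tr(P^2)=\phi^2$ because $P=q\tq^\tp$, and $r'+P=[\Gamma,r]$ has entries
$(t_i-t_j)r_{ij}$.
\end{proof}

For $n=1$ we have $u=U$, $q=\tq=w$ and $\phi=\Phi(u)$. Then $\phi'=-\Phi'(u)\phi$, so that
$\phi''=\Phi''(u)\phi^2+\Phi'(u)^2\phi$ and $4w'^2=\phi'^2/\phi=\Phi'(u)^2\phi$. The identity
becomes a differential equation for the profile:
\begin{equation}\label{eq:ode}
1-\tfrac12\Phi''(u)=\frac{u}{\Phi(u)^2}\qquad\text{for }u>0.
\end{equation}

For general $n$ the last sum in \eqref{eq:id} is nonpositive by \eqref{eq:signs}. To handle
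the other sum, observe that
$4q_i'\tq_i'\phi_i=4(q_i'\tq_i)(q_i\tq_i')\leq\phi_i'^2$. This is of no use where $\phi_i$
vanishes, and there we rely on the next lemma.

\begin{lem}\label{lem:zero}
At any point where $\phi_i=0$ one has $q_i'\tq_i'\leq0$.
\end{lem}

Combining these facts, we obtain the following implication at every point of $\rr^n$ and for
every $\kappa\in\rr$:
\begin{equation}\label{eq:key}
\phi_i'=-\kappa\phi_i\ \text{ for all }i\quad\Longrightarrow\quad
u\leq\phi^2-\tfrac12\phi''+\tfrac12\kappa^2\phi.
\end{equation}
The hypothesis is our analogue of constant mean curvature.

\begin{prop}\label{prop:finite}
For all $n\geq1$ and $t_1<\dots<t_n$, we have $\phi\geq\Phi(u)$ on $\rr^n$.
\end{prop}

\begin{proof}
We use induction on $n$. For $n=1$ there is equality. Assume that the claim holds for fewer
than $n$ times and fails for $t_1,\dots,t_n$. Then for some $\ep>0$ the function
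\[H=\Phi(u)-\ep u-\phi,\]
which is smooth on $\rr^n$ by \eqref{eq:ulow}, takes a positive value.

We claim that $H$ attains its supremum. Since $\phi\geq0$ and $\Phi(u)=o(u)$ at infinity,
$H$ is bounded above and $u$ is bounded on the set $\{H>0\}$. By \eqref{eq:ulow}, the
coordinates of $\xi$ are bounded below on this set. So there is a maximizing sequence along
which every coordinate converges in $\rr\cup\{+\infty\}$. Suppose that some coordinate tends
to $+\infty$. By Lemma \ref{lem:reg}, $\sup H$ is then a value of the corresponding function
for fewer times, or $0$ if no time remains. By the induction hypothesis this gives
$\sup H\leq0$, which is false. The claim follows.

From now on everything is evaluated at a maximizer. Let $\kappa=\Phi'(u)-\ep$. By
\eqref{eq:phii}, the first order conditions are
\[0=\p_iH=-\kappa\phi_i-\phi_i',\qquad i=1,\dots,n.\]
This is the hypothesis of \eqref{eq:key}, and summing over $i$ gives $\phi'=-\kappa\phi$.
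The second order condition along the diagonal is
\[0\geq H''=\Phi''(u)\phi^2-\kappa\phi'-\phi''=\Phi''(u)\phi^2+\kappa^2\phi-\phi''.\]
Inserting this in \eqref{eq:key} and using \eqref{eq:ode}, we get
\[u\leq\phi^2\big(1-\tfrac12\Phi''(u)\big)=u\,\frac{\phi^2}{\Phi(u)^2}.\]
As $u>0$ and $\phi\geq0$, it follows that $\phi\geq\Phi(u)$. Then $H<0$ at its maximizer, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:iso} and \ref{thm:diff}]
Suppose first that $g$ is finite exactly at $t_1,\dots,t_n$, with values $\xi_i$. Theorem
\ref{thm:diff} is then Proposition \ref{prop:finite}. Define smooth functions $\theta$ and
$\psi$ on $\rr$ by
\[U(\theta(m))=u(\xi+m),\qquad\FU(\psi(m))=F_g(m).\]
By \eqref{eq:Phi} and Proposition \ref{prop:finite}, $\theta'=\phi/\Phi(u)\geq1$. Since $U$
is decreasing,
\[-\log F_g(m)=\int_0^\infty ds\,U(\theta(m+s))\leq\int_0^\infty ds\,U(\theta(m)+s)
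=-\log\FU(\theta(m)).\]
In other words $\psi\geq\theta$. Taking the logarithmic derivative in the definition of
$\psi$ now gives $U(\psi)\psi'=U(\theta)\geq U(\psi)$, so $\psi'\geq1$. Thus
$T_g=\psi^{-1}$ is increasing and $1$-Lipschitz, and $X_g\eqd T_g(\chi)$.

For general $g$, choose a sequence $(s_j)$ such that the points $(s_j,g(s_j))$ are dense in
$\{(t,g(t)):g(t)<\infty\}$. Let $g^n$ equal $g$ on $\{s_1,\dots,s_n\}$ and $\infty$
elsewhere. Since $\aip$ is continuous, $X_{g^n}\uparrow X_g$. The quantiles $T_{g^n}(s)$ are
therefore nondecreasing in $n$. As these functions are $1$-Lipschitz, their limit $T_g$ is
either identically $\infty$, or finite, nondecreasing and $1$-Lipschitz. In both cases
$X_g\eqd T_g(\chi)$. If $F_g(m)\geq\FU(a)$, then $T_g(a)\leq m$, so $T_g(a+s)\leq m+s$, and
\eqref{eq:iso} follows.

Finally, $F_{g^n}\downarrow F_g$ pointwise. On the interior of $\{F_g>0\}$ the concave
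functions $\log F_{g^n}$ have a finite limit, so they converge locally uniformly, and their
derivatives converge almost everywhere and locally boundedly. Since $\Phi$ is continuous on
$[0,\infty)$, \eqref{eq:diff} passes to the limit.
\end{proof}

It remains to prove the three lemmas. Inequality \eqref{eq:lattice} says that $\log F$ is
$L^\natural$-concave in the terminology of \cite{Mur03}. It is closely related to the
monotone couplings of \cite{CH14} and to the discrete log-concavity of \cite{BKM24}.

\begin{proof}[Proof of Lemma \ref{lem:lattice}]
For partitions $\nu$ and $\lambda$, write $\nu\prec\lambda$ if
$\lambda_1\geq\nu_1\geq\lambda_2\geq\nu_2\geq\cdots$. The Robinson--Schensted--Knuth
correspondence (see \cite{Joh03,Kra06}) is a bijection between arrays
$(\omega(i,j))_{i+j\leq2N}$ of nonnegative integers and sequences of partitions
\[\emptyset=\nu^0\prec\lambda^1\succ\nu^1\prec\lambda^2\succ\cdots\prec\lambda^{2N-1}
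\succ\nu^{2N-1}=\emptyset,\]
under which $\lambda^i_1=G(i,2N-i)$ and
$\sum\omega(i,j)=\sum_i|\lambda^i|-\sum_i|\nu^i|$. Each partition has at most $N$ nonzero
parts. Listing the first $N$ parts of all of them, we obtain a random point of some $\zz^d$.
Its law has the form $\pi(x)=Cb^{\ell(x)}\mathbf 1_{x\in\Omega}$, where $\ell$ is linear and
$\Omega$ is defined by constraints of the types $x_\alpha\leq x_\beta$, $x_\alpha\geq0$ and
$x_\alpha=0$.

Let $x,y\in\Omega$ and let $k\geq0$ be an integer. The points $(x-k)\vee y$ and
$x\wedge(y+k)$ satisfy each of these constraints, and their sum is $x+y$. Hence
\begin{equation}\label{eq:pi}
\pi(x)\pi(y)\leq\pi\big((x-k)\vee y\big)\,\pi\big(x\wedge(y+k)\big)\qquad
\text{for all }x,y\in\zz^d.
\end{equation}
Mark the $n$ coordinates which correspond to $t_1,\dots,t_n$ in \eqref{eq:lpp}. Let
$\pi_\xi$ be the restriction of $\pi$ to the set where they are at most $\xi_1,\dots,\xi_n$,
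and let $F_N(\xi)$ be its total mass. By \eqref{eq:pi}, the functions
\[f_1=\pi_\xi(\cdot+k),\quad f_2=\pi_\eta,\quad f_3=\pi_{(\xi-k)\vee\eta},\quad
f_4=\pi_{\xi\wedge(\eta+k)}(\cdot+k)\]
satisfy $f_1(x)f_2(y)\leq f_3(x\vee y)f_4(x\wedge y)$. The four functions theorem
\cite{AD78} asserts that this condition, for nonnegative functions on a finite distributive
lattice, implies $\sum f_1\sum f_2\leq\sum f_3\sum f_4$. Applying it on boxes which increase
to $\zz^d$, we obtain \eqref{eq:lattice} for $F_N$, with $m=k$. Now replace each threshold
$\xi_i$ by $c_1N+c_2N^{1/3}(\xi_i-t_i^2)$, do the same for $\eta$, and take
$k=\lfloor c_2N^{1/3}m\rfloor$. The function $F$ is continuous because its marginals are, so
\eqref{eq:lpp} yields \eqref{eq:lattice}.

The case $m=0$ implies $F(\xi\wedge\eta)\geq F(\xi)F(\eta)$. For the last assertion, apply
this repeatedly to the vectors with $i$th coordinate $\xi_i$ and all other coordinates equal
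to $M$, and let $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:reg}]
We use the standard formula
\[\int_{-\infty}^\infty d\lambda\,e^{\lambda s}\Ai(x+\lambda)\Ai(y+\lambda)
=\frac1{\sqrt{4\pi s}}\,e^{-\frac{(x-y)^2}{4s}-\frac s2(x+y)+\frac{s^3}{12}},\qquad s>0\]
(see \cite{Joh03}). It shows that, for $i<j$, $L_{ij}$ is the first integral in
\eqref{eq:L} minus this Gaussian kernel with $s=t_j-t_i$. In a horizontal half strip $\Ai$
decays faster than any exponential. So $L_{ij}$ is entire, and there is a $\delta>0$ such
that, for each $c$,
\[|L_{ij}(x,y)|\leq Ce^{-\delta\re(x+y)}\qquad\text{if }\re x,\re y\geq-c\text{ and }
|\im x|,|\im y|\leq1.\]
Shift variables so that the determinant is taken on $\{1,\dots,n\}\times[0,\infty)$, with
kernel $L_{ij}(x+\xi_i,y+\xi_j)$. For complex $\xi$ with $\re\xi_i\geq-c$ and
$|\im\xi_i|\leq1$, this kernel is bounded by $Cv_i(x)v_j(y)$, where
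$v_i(x)=e^{-\delta(x+\re\xi_i)}$. By Hadamard's inequality, the Fredholm series for $F(\xi)$
and for the first minor $F(\xi)R_{ij}(x+\xi_i,y+\xi_j)$ converge uniformly in this region,
and the minor is bounded by $C'v_i(x)v_j(y)$. We also have
$q_i=\Ai(\xi_i)+\sum_k\int_0^\infty dy\,R_{ik}(\xi_i,y+\xi_k)\Ai(y+\xi_k)$, and similarly
for $\tq$.

It follows that $F$, $Fr$, $Fq$ and $F\tq$ are holomorphic, and that the last three are
$O(e^{-\delta\min_i\re\xi_i})$. The terms of the series for $F$ in which the index $j$
appears add up to $O(e^{-2\delta\re\xi_j})$, and the other terms form the series with $t_j$
removed. All the assertions now follow from Cauchy's estimates and the positivity of $F$ on
$\rr^n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:zero}]
Suppose that $\phi_i=0$ and $q_i'\tq_i'>0$ at $\xi^0$. Since $\phi_i\geq0$ everywhere, at
every zero of $\phi_i=q_i\tq_i$ we have
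\begin{equation}\label{eq:dbl}
q_i'\tq_i+q_i\tq_i'=0.
\end{equation}
One of $q_i$ and $\tq_i$ vanishes at $\xi^0$, so by \eqref{eq:dbl} both do. Near $\xi^0$ the
zero set of $q_i$ is a connected smooth hypersurface $Z$ on which $q_i'\tq_i'>0$. By
\eqref{eq:dbl} again, $\tq_i$ vanishes on $Z$. The two gradients are therefore parallel on
$Z$, say $\nabla\tq_i=\gamma\nabla q_i$, and $\gamma=\tq_i'/q_i'>0$. For $j\neq i$,
\eqref{eq:off} and \eqref{eq:signs} give
\[\gamma\,(\p_jq_i)^2=\p_jq_i\,\p_j\tq_i=r_{ij}r_{ji}\phi_j\leq0\qquad\text{on }Z.\]
So the normal to $Z$ is everywhere parallel to $e_i$, and $Z$ is an open piece of the
hyperplane $\{\xi_i=\xi^0_i\}$. By analyticity, $\phi_i$ vanishes on the whole hyperplane.
But when the other coordinates tend to $+\infty$, Lemma \ref{lem:reg} shows that
$\phi_i=-\p_iu$ tends to $w(\xi^0_i)^2>0$. This is a contradiction.
\end{proof}

We come last to the right tail and the case of equality. The upper bound below combines
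\eqref{eq:GOE} with a union bound, as in \cite{FV21}.

\begin{proof}[Proof of Proposition \ref{prop:tail}]
Since $F_g(m)\leq\FU(m+g(t))$ for every $t$, we have $X_g=\infty$ almost surely if $g$ is
unbounded below. So we may assume that $\inf g=0$, and then $T_g(s)\geq s$ for all $s$.

Suppose that $F_g(m)>0$ for some $m\geq0$. We will prove \eqref{eq:sum} by a second moment
argument. Let $\rho(x)=\int_x^\infty dy\Ai(y)^2$ and $p(x)=\int_x^\infty dy\,\rho(y)$. The
asymptotics of the Airy function give $\rho(x)\leq Ce^{-x/2}$ on $\rr$, and
\[\rho(x)e^{-x/2}\leq Cp(x),\qquad e^{-\frac43(x+1)^{3/2}}\leq Cp(x)\qquad\text{for }x\geq0.\]
Hence, for $x,\lambda,\sigma\geq0$, the integral
$J_x(\lambda,\sigma)=\int_x^\infty dy\Ai(y+\lambda)\Ai(y-\sigma)$ satisfies
\begin{equation}\label{eq:J}
J_x(\lambda,\sigma)^2\leq\rho(x)\rho(x-\sigma)\leq Ce^{\sigma/2}p(x).
\end{equation}
For each $k$ with $g_k<\infty$, pick $s_k\in[k,k+1]$ with $g(s_k)\leq g_k+1$, and put
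$x_k=m+g_k+1$. Let $N_k$ be the number of curves of the Airy line ensemble above $x_k$ at
time $s_k$. Since the ensemble is determinantal, $\Var N_k\leq\ee N_k=p(x_k)$. If $k\neq l$
have the same parity, then $|s_k-s_l|\geq\frac12|k-l|\geq1$, and by \eqref{eq:L} and
\eqref{eq:J},
\[\Cov(N_k,N_l)=\int_0^\infty d\lambda\int_0^\infty d\sigma\,
e^{-|s_k-s_l|(\lambda+\sigma)}J_{x_k}(\lambda,\sigma)J_{x_l}(\lambda,\sigma)
\leq C\,\frac{\sqrt{p(x_k)p(x_l)}}{(k-l)^2}.\]
Let $S$ be a finite sum of variables $N_k$ with distinct indices of the same parity. Then
$\Var S\leq C\,\ee S$, so Chebyshev's inequality gives
$F_g(m)\leq\pp(S=0)\leq C/\ee S$. Therefore $\sum_kp(x_k)<\infty$, and \eqref{eq:sum} holds
with $m+2$ in place of $m$.

Conversely, suppose that the sum in \eqref{eq:sum} converges for $m=m_0\geq0$. Fix an
integer $M\geq1$ and let $\ep=M^{-2}$. By \eqref{eq:GOE} and the bound
$1-\FO(x)\leq Ce^{-\frac23x^{3/2}}$,
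\[\pp\Big(\sup_{0\leq t\leq1/M}\aip(t)>x+\ep\Big)\leq1-\FO(4^{1/3}x)
\leq Ce^{-\frac43x^{3/2}}\qquad\text{for }x\geq0.\]
Divide each $[k,k+1]$ into $M$ equal intervals and use stationarity. As
$(m+g_k)^{3/2}-m^{3/2}$ is nondecreasing in $m$, we get for $m\geq m_0$
\[\pp(X_g>m+\ep)\leq CM\sum_ke^{-\frac43(m+g_k)^{3/2}}\leq C'e^{-\frac43m^{3/2}},\]
where $C'$ does not depend on $m$. In particular $X_g$ is almost surely finite. Since
$1-\FU(x)\sim(16\pi)^{-1}x^{-3/2}e^{-\frac43x^{3/2}}$, the right side is smaller than
$1-\FU(m-\ep)$ for large $m$. This means that $T_g(s)\leq s+2\ep$ for large $s$, so
$T_g(s)-s\to0$. The difference is nonincreasing by Theorem \ref{thm:iso}.

If $g$ is finite at exactly one point, then $T_g(s)=s$. Suppose conversely that $T_g(s)-s$
is constant. The constant is $0$, so $X_g\eqd\chi$. By \eqref{eq:sum}, $g_k\to\infty$ as
$|k|\to\infty$, and hence a minimizing sequence for $g$ has a limit point $t_*$. By
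continuity $X_g\geq\aip(t_*)$. These two variables have the same law, so they are almost
surely equal. If $g(t)$ were finite for some $t\neq t_*$, we would get
$\aip(t)-\aip(t_*)\leq g(t)$ almost surely. This contradicts the Brownian Gibbs property
\cite{CH14}. Indeed, take an interval which contains $t$ in its interior and does not contain
$t_*$. Given the rest of the ensemble, $s\mapsto\aip(s)-s^2$ is on this interval a Brownian
bridge conditioned to stay above a continuous curve, so its value at $t$ is unbounded above.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kpz}]
By \eqref{eq:var} and Theorem \ref{thm:iso} we may take $X=T_g(\chi)$. Then
$\mu_X=T_g(\mu)$, and (i) follows from the Lipschitz bound.

For (ii), write $\chi-\ee\chi=A+B$ with $A=X-\ee X$. Both $A$ and $B$ are centered,
nondecreasing functions of $\chi$. If $f$ is convex and Lipschitz, with right derivative
$f'$, then $\ee f(A+B)\geq\ee f(A)+\ee[f'(A)B]$. The last term is the covariance of two
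nondecreasing functions of $\chi$, so it is nonnegative. A general convex $f$ is an
increasing limit of Lipschitz convex functions.

For (iii), let $\tilde\chi$ be an independent copy of $\chi$. Then
\[2\Var X=\ee\big(T_g(\chi)-T_g(\tilde\chi)\big)^2\leq\ee(\chi-\tilde\chi)^2=2\Var\chi.\]
Since $\chi$ has a positive density, equality holds exactly when $T_g(s)-s$ is constant. By
Proposition \ref{prop:tail}, this happens exactly when $\fh_0$ is a narrow wedge.

In (iv) we have $T_g(s)=as+b$. As $T_g(s)-s$ has a finite limit, $a=1$, and Proposition
\ref{prop:tail} applies again.
\end{proof}

\end{document}
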